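\documentclass[11pt,fleqn]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ind}{Index}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Neg}{Neg}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

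\begin{document}

\title{$K$-homology and index theory for maximally hypoelliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper computes the geometric $K$-cycle of an arbitrary $*$-maximally hypoelliptic operator. Baum and van Erp \cite{BvE} did this for the Heisenberg calculus on a co-orientable contact manifold. We remove the hypotheses on the geometry. The contact structure is replaced by any system of weighted vector fields satisfying H\"ormander's condition. The depth is arbitrary, the osculating groups may vary from point to point, and the ranks of the filtration may jump.

Let $X$ be a closed manifold with such a filtration, and let
\[ P\;\colon\; C^\infty(X,F^0)\to C^\infty(X,F^1)\]
be a differential or pseudodifferential operator such that $P$ and $P^*$ are maximally hypoelliptic. Then $P$ has a class $[P]\in KK^0(C(X),\CC)$. From the principal symbol of $P$ we write down a \emph{finite} Hermitian matrix $A(x,\xi)$, for $(x,\xi)\in T^*X$. Its entries are integrals over a ball, and are quadratic in $\xi$ and in the principal symbol.
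\vskip 6pt
\noindent{\bf Theorem.} {\it The matrix $A(x,\xi)$ is invertible. Its negative eigenspaces form a vector bundle $E$ on the sphere bundle $\pi\colon\Sigma X=S(T^*X\oplus\RR)\to X$, and}
\begin{equation}\label{main}
[P]\;=\;\mu(\Sigma X,E,\pi).
\end{equation}
Here $\mu$ is the isomorphism from geometric to analytic $K$-homology. As in \cite{BvE}, the construction involves a polynomial degree $N$ which has to be large. The precise statement is Theorem \ref{genthm}. It gives a local characteristic class formula for the index, and it holds equivariantly.

Several extensions of \cite{BvE} are known. Goffeng and Kuzmin \cite{GK} construct $K$-cycles on filtered manifolds whose osculating groups are mutually isomorphic and have flat generic coadjoint orbits, under a further surjectivity condition in $K$-theory. On any filtered manifold, Mohsen \cite{Mo20} expresses the index through a family of operators on the infinite dimensional spaces $L^2(G_x)$ of the osculating groups. A $KK$-theoretic formula of the same nature is due to Kasparov; see \cite{Ti}. For singular filtrations, Mohsen's theorem \cite{Mo22} gives the index in terms of the inverse of a Connes--Thom isomorphism, which has to be computed in each case. Gorokhovsky and van Erp \cite{GvE,GvE2} have local and equivariant formulas on contact manifolds. What is new in \eqref{main} is a bundle of finite rank, given by one formula for all filtrations, with no isomorphism to invert and no class to lift.

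Goffeng and Helffer \cite{GH} asked whether sub-Laplacians, the main examples of \cite{BvE}, can have non-zero index in step greater than two. They proved that the index vanishes in many cases. We show that non-zero index occurs in every step (Theorem \ref{sublap}).

\subsection*{Sources of the method}
We use the Poincar\'e duality of Kasparov \cite{Ka88} and Connes--Skandalis \cite{CS}. Coupling $P$ to Clifford multiplication by the position variable is also the idea behind \cite{Mo20,Ti}. Reading an index from the signature of a truncation is the idea of the spectral localizer of Loring and Schulz-Baldes \cite{LS}; see also \cite{Kaad,SB}. Our truncation differs from theirs in that it does not use spectral subspaces. The charts of section \ref{scaling} are a variant of those of Nagel, Stein and Wainger \cite{NSW}.

\section{The problem and the solution}

\subsection{$K$-homology}\label{Khom}
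A $K$-cycle $(M,E,\varphi)$ for $X$ has three ingredients: a closed Spin$^c$ manifold, a complex vector bundle on it, and a map $\varphi\colon M\to X$. Pushing forward the twisted Dirac operator gives an isomorphism $\mu$ from geometric to analytic $K$-homology \cite{BD,BHS}. The index problem of Baum and Douglas is to find a $K$-cycle for a given analytic class.

Let $\Op\colon K^0(T^*X)\to KK^0(C(X),\CC)$ be the isomorphism which sends an elliptic symbol to the class of its operator. View $\Sigma X$ as the fiberwise one point compactification of $T^*X$, with the Spin$^c$ structure that extends the one on $T^*X$. We use the Atiyah--Singer theorem in the following form \cite{BD}. If the image of $\alpha\in K^0(T^*X)$ in $K^0(\Sigma X)$ is $[E]-[\pi^*E_0]$, then
\begin{equation}\label{clutch}
\Op(\alpha)=\mu(\Sigma X,E,\pi).
\end{equation}

\subsection{Filtrations}
Let $n=\dim X$. A \emph{filtration} is a chain of finitely generated $C^\infty(X)$-modules of vector fields
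\[ 0=\FF^0\subseteq\FF^1\subseteq\dots\subseteq\FF^r=C^\infty(TX),\qquad [\FF^i,\FF^j]\subseteq\FF^{i+j},\]
where $\FF^j=\FF^r$ for $j>r$. Any weighted H\"ormander system generates one. If each $\FF^j$ is the module of sections of a subbundle $H^j$, then $X$ is a \emph{filtered manifold}.

A \emph{presentation} of the filtration consists of a graded Euclidean vector bundle $\Lg=\Lg^1\oplus\dots\oplus\Lg^r$, a bundle map $\natural\colon\Lg\to TX$, and a skew fiberwise bracket $\Lg^i\times\Lg^j\to\Lg^{i+j}$, such that
\begin{equation}\label{pres}
\FF^j=\natural\, C^\infty(\Lg^1\oplus\dots\oplus\Lg^j),\qquad [\natural a,\natural b]-\natural[a,b]\in\FF^{i+j-1}
\end{equation}
for sections $a$ of $\Lg^i$ and $b$ of $\Lg^j$. Presentations always exist. Take for $\Lg^i$ the trivial bundle on a set of generators of $\FF^i$, and for the bracket the top weight part of a set of structure functions. The Jacobi identity is not needed. On a filtered manifold we take the bundle of osculating Lie algebras $\bigoplus H^j/H^{j-1}$, with $\natural$ a splitting.

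We fix a presentation. Multiplying the metric by a constant, we arrange that $|[a,b]|\le c_0|a||b|$, where $c_0$ is a small absolute constant fixed in Lemma \ref{chart}. The dilation $\delta_t$ acts on $\Lg^i$ as $t^i$, and $Q=\sum i\operatorname{rank}\Lg^i$.

We also fix linear graded maps $a\mapsto\tilde a$ from $\Lg_x$ to $C^\infty(\Lg)$, smooth in $x$, with $\tilde a(x)=a$. Let $\exp_xa$ be the image of $x$ under the time one flow of $\natural\tilde a$. On a filtered manifold, radial parallel transport for a graded connection gives the usual exponential map. Finally we fix a Riemannian metric, and a Hermitian metric and unitary connection on $F=F^0\oplus F^1$. Nearby fibers of $F$ are identified by parallel transport along short geodesics.

\subsection{The problem}
Vector fields in $\FF^i$ have order $i$. Put
\[ D=\begin{pmatrix}0&P^*\\P&0\end{pmatrix}.\]
We consider operators of two types.

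(a) $P$ is a differential operator of order $m\ge1$. Modulo lower order it is a finite sum
\begin{equation}\label{typea}
\sum\phi\,\nabla_{\natural a_1}\cdots\nabla_{\natural a_j},
\end{equation}
where $\phi\colon F^0\to F^1$ is a bundle map and the $a_i$ are homogeneous sections of $\Lg$ of total weight $m$.

(b) $P$ is a classical pseudodifferential operator of order $m=1/2$ in the calculus of the filtration \cite{AMY,vEY,DH}. Separating the leading term of the kernel gives
\begin{equation}\label{typeb}
Du(y)=\int_{\Lg_y}\chi_0(w)\,k(y,w)\big(u(\exp_yw)-u(y)\big)\,dw+D'u(y).
\end{equation}
Here $D'$ is bounded on $L^2$ and $\chi_0$ is a cutoff near the zero section. The odd endomorphism $k(y,w)$ is smooth for $w\ne0$, is homogeneous of degree $-Q-\frac12$ for the dilations, and satisfies $k(y,-w)=k(y,w)^*$.

A pseudodifferential operator of any other order, including order zero, is brought to type (b) by composing it with $R^*R$, where $R$ has suitable order and invertible principal symbol. This does not change its class.

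The filtration has a scale of Sobolev spaces $H^\nu$, $\nu\in\RR$ \cite{AMY,DH}. We have $H^0=L^2$, the inclusions are compact, $\bigcap H^\nu=C^\infty$ is dense in each $H^\nu$, and operators of order $j$ map $H^{\nu+j}$ to $H^\nu$. We assume that $P$ is \emph{$*$-maximally hypoelliptic}:
\[ Du\in H^\nu\;\Longrightarrow\;u\in H^{\nu+m}\qquad\text{for all }\nu\text{ and all distributions }u.\]
For differential operators this is equivalent to injectivity of the principal symbols of $P$ and $P^*$ in the non-trivial representations of the Helffer--Nourrigat cone \cite[Theorem C]{AMY}. On a filtered manifold it holds for every Heisenberg-elliptic operator \cite{DH}.

It follows that $D$ is essentially self-adjoint, has compact resolvent and smooth eigensections, and that $\Dom D^j=H^{jm}$ for integers $j\ge0$.

\begin{lemma}\label{maximal}
If $R$ is a differential operator of order at most $j$, then
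\begin{equation}\label{words}
\tau^j\|Ru\|\le C\,\|(1+\tau^{2m}D^2)^{j/2m}u\|\qquad(0<\tau\le1).
\end{equation}
The operator $D(1+D^2)^{-1/2}$ defines a class $[P]\in KK^0(C(X),\CC)$.
\end{lemma}
\begin{proof}
It is enough to prove \eqref{words} for $\tau=1$. For $m=1/2$ it says that $R$ is bounded on $H^j=\Dom D^{2j}$. For integer $m$, the operator $(R^*R)^m$ has order at most $2jm$, so $\|(R^*R)^mu\|\le C\|(1+D^2)^ju\|$. Apply the Heinz inequality with exponent $1/2m$.

If $R$ has order at most $m-1$, we obtain $\|R(D\pm i\lambda)^{-1}\|\le C\lambda^{-\min(1,1/m)}$ for $\lambda\ge1$. (In type (b) such an $R$ is bounded.) This applies to $R=[D,f]$ with $f$ smooth. Now use
\begin{equation}\label{resolvent}
D(1+D^2)^{-1/2}=\frac1\pi\int_0^\infty\sum_\pm\big(D\pm i\sqrt{1+\lambda^2}\big)^{-1}d\lambda .
\end{equation}
The commutator with $f$ is a norm convergent integral of compact operators.
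\end{proof}

The problem is to find a $K$-cycle for $[P]$.

\subsection{The solution}
The construction uses two small positive numbers $s,t$ and an integer $N$.

{\vskip 6pt\noindent\bf The Spin$^c$ manifold $M$ and the map $\varphi$.}
We take $M=\Sigma X$ and $\varphi=\pi$. Put
\[ \Lh_x=\ker(\natural\delta_t\colon\Lg_x\to T_xX),\qquad V_x=\Lh_x^\perp .\]
The isomorphism $\natural\delta_t\colon V_x\to T_xX$ identifies $T_x^*X$ with $V_x^*=V_x$. Let $\pr$ be the orthogonal projection onto $V=V_x$, and let $B_\rho$ be the ball of radius $\rho$ in $V$.

{\vskip 6pt\noindent\bf The model operator.}
For $a\in\Lg_x$ define a vector field on $B_{20}$ by
\begin{equation}\label{Y}
Y_a(v)=\Big(\pr\circ\frac{e^{\ad v}-1}{\ad v}\Big|_V\Big)^{-1}\pr\big(e^{\ad v}a\big).
\end{equation}
The power series are finite. Put $\hat Y_a=Y_a+\frac12\operatorname{div}Y_a$.

In type (a), let $P_0=\sum\phi(x)\hat Y_{a_1(x)}\cdots\hat Y_{a_j(x)}$, with the sum as in \eqref{typea}. Let $D_0$ be the odd operator formed from $P_0$ and its formal adjoint. In type (b), let
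\[ D_0u=\int_{|w|\le1}k(x,w)\big(e^{\hat Y_w}u-u\big)\,dw ,\]
where $e^{\hat Y_w}$ is the action of the time one flow of $Y_w$ on half-densities. In both cases $D_0$ is odd and symmetric on $F_x$-valued functions supported in $\overline B_1$. It depends only on the principal part of $P$ at $x$, the bracket of $\Lg_x$, and $\Lh_x$.

{\vskip 6pt\noindent\bf The complex vector bundle $E$.}
Let $\Lambda=\Lambda^+\oplus\Lambda^-$ be the exterior algebra of $V\otimes\CC$. For $z\in V\otimes\CC$ put $c(z)=z\wedge+(z\wedge)^*$, so that $c(z)^2=|z|^2$. Let $\Gamma_F$ be the grading operator of $F$. Put $\ell=\max(2,m)$ and
\[ W_x=(1-|v|^2)_+^{\ell+1}\cdot\{\text{polynomials on }V\text{ of degree}\le N\}\otimes F_x\otimes\Lambda .\]
This is a graded vector bundle $W=W^+\oplus W^-$ of finite rank on $X$, with grading operator $\Gamma$. For $\xi\in T_x^*X$ set
\[ L_0=s^mD_0\otimes1+20\,\Gamma_F\otimes c(v-i\xi).\]
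Define the Hermitian endomorphism $A(x,\xi)$ of $W_x$ by
\begin{equation}\label{A}
\ang{Au,u}=\|L_0u^+\|^2-\|u^+\|^2+4\operatorname{Re}\ang{L_0u^+,u^-}-\|L_0u^-\|^2+\|u^-\|^2 ,
\end{equation}
where $u=u^++u^-$ and the norms are those of $L^2(V)$.

The term $\Gamma_F\otimes c(-i\xi)$ anticommutes with the rest of $L_0$. Therefore
\begin{equation}\label{Axi}
\|L_0u\|^2\ge400|\xi|^2\|u\|^2,\qquad A(x,\xi)=A(x,0)+40\,\Gamma_F\otimes c(-i\xi)+400|\xi|^2\Gamma .
\end{equation}
So $A/(1+400|\xi|^2)$ extends smoothly to $\Sigma X$, with value $\Gamma$ at infinity. We let $E$ be the sum of its negative eigenspaces.

\begin{theorem}\label{genthm}
Let $X$ be a closed manifold with any filtration, and let $P$ be a $*$-maximally hypoelliptic operator of type (a) or (b). Put $\kappa=2r(\ell+n+2)$. There is $s_0>0$ such that, whenever
\begin{equation}\label{range}
0<s\le s_0,\qquad N\ge s^{-\kappa},\qquad 0<t\le N^{-\kappa},
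\end{equation}
the matrix $A(x,\xi)$ is invertible for all $(x,\xi)\in T^*X$, and
\[ [P]=\mu(\Sigma X,E,\pi).\]
\end{theorem}

For instance, one may take $s=1/\log N$ and $t=2^{-N}$, for all sufficiently large $N$. The threshold $s_0$ depends on $P$, in particular on the constants in \eqref{words}. We do not compute it.

\subsection{Characteristic class formula}
Applying the Chern character gives the following.

\begin{corollary}
We have $\ch[P]=\pi_*\big(\ch(E)\cup\Td(\Sigma X)\cap[\Sigma X]\big)$. In particular
\[ \Ind P=\int_{\Sigma X}\ch(E)\wedge\Td(\Sigma X).\]
\end{corollary}

The formula is local. The class $\ch(E)$ is represented by the Chern--Weil form of the projection $\frac12(1-A|A|^{-1})$, and $A(x,\xi)$ involves only data at $x$.

\begin{remark}
Suppose that a compact Lie group preserves $P$ and the choices made above. On a filtered manifold such choices exist by averaging. The cutoffs and subspaces in the proof are radial or spectral, and the topological theorems used there hold equivariantly. So \eqref{main} then holds in equivariant $K$-homology.
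\end{remark}

\subsection{Examples}

\begin{example}
On a filtered manifold $\Lh_x=0$, and $A$ does not depend on $t$. Formula \eqref{Y} gives the left invariant vector fields of the osculating group $G_x$ in exponential coordinates. For a differential operator, $P_0$ is the usual model operator on $G_x$. The entries of the form \eqref{A} are then integrals of polynomials over the unit ball. They are universal polynomials in $s$, $\xi$, the structure constants of $\Lg_x$, and the real and imaginary parts of the coefficients of $P_0$.

On a contact manifold no co-orientation is needed. If there is one, our cycle is equivalent to that of \cite{BvE}, because $\mu$ is injective. The Fock space cycle of \cite{BvE} is in general much smaller, and remains the better tool in that case.
\end{example}

The next result shows that the cycle can be non-trivial in every step, even for the simplest differential operators. Let $G$ be a stratified group with sub-Laplacian $\Delta$, and let the $T_j$ be a basis of $\Lg^2$. On a compact quotient $X$ of $G$ by a lattice, consider
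\[ P_\gamma=\Delta\otimes I_k-i\sum_j\gamma_jT_j,\qquad\gamma_j\;\colon\;X\to M(k,\CC).\]

\begin{theorem}\label{sublap}
For every $r\ge3$ there are a stratified group $G$ of step $r$, a compact quotient $X$, and smooth $\gamma_j$, such that $P_\gamma$ is Heisenberg-elliptic and $\Ind P_\gamma=\pm2$.
\end{theorem}

The proof is in section \ref{final}. It is independent of Theorem \ref{genthm}.

\section{Outline of the proof}

Theorem \ref{genthm} is proved in three steps.

\vskip 6pt\noindent{\bf Step 1.} In section \ref{scaling} we construct a chart of size $t$ at each point $x$. In it $t^mD$ is close to $D_0$, and $(st)^mD$ almost commutes with smooth functions.

\vskip 6pt\noindent{\bf Step 2.} In section \ref{duality} we twist $(st)^mD$ by a Bott element supported in this chart. The result is a family $L$ of operators on $X$, parametrized by $\Sigma X$, whose index is Poincar\'e dual to $[P]$.

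\vskip 6pt\noindent{\bf Step 3.} In section \ref{computing} we show that the low spectrum of $L$ is approximated by $W$, and deduce that $\Ind L=[E]-[\pi^*W^-]$.
\vskip 6pt

From now on \eqref{range} is in force. Constants $C$ and $O(\cdot)$ terms are uniform in $x,\xi,s,t,N$. The letter $\eps$ denotes any quantity that tends to $0$ with $s$, uniformly in the other variables.

\section{Local geometry of filtrations}\label{scaling}

\subsection{Rescaled charts}
Put $\Phi(v)=\exp_x(\delta_tv)$ for $v\in V$.

\begin{lemma}\label{chart}
If $c_0$ and $t$ are small, then $\Phi$ embeds $B_4$ in $X$. For each section $a$ of $\Lg^i$,
\[ \Phi^*(t^i\natural a)=Y_{a(x)}+O(t)\qquad\text{in }C^j(B_4)\text{ for every }j .\]
\end{lemma}
\begin{proof}
For $a\in\Lg_x$ put $Z_a=\natural(\delta_ta)^\sim$. For $y$ near $x$, the map $a\mapsto\tilde a(y)$ is an isomorphism $\Lg_x\to\Lg_y$. So \eqref{pres} gives
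\[ [Z_a,Z_b](y)=Z_{C_y(a,b)}(y).\]
The bilinear map $C_y$ is smooth in $(x,y,t)$, including $t=0$. For $y=x$ and $t=0$ it is the bracket of $\Lg_x$, because terms of lower weight carry a positive power of $t$.

Let $\varphi_\lambda$ be the flow of $Z_v$, for $|v|\le20$, and put $y_\lambda=\varphi_\lambda(x)$. Define $T_\lambda\in GL(\Lg_x)$ by
\[ \dot T_\lambda a=-C_{y_\lambda}(v,T_\lambda a),\qquad T_0=1 .\]
Then $d\varphi_\lambda^{-1}\big(Z_{T_\lambda a}(y_\lambda)\big)$ has derivative zero, so $d\varphi_\lambda(Z_a(x))=Z_{T_\lambda a}(y_\lambda)$. Hence the kernel of $a\mapsto Z_a(\Phi(v))$ is $T_1\Lh_x$. By variation of constants,
\[ d\Phi_v(w)=Z_{T_1Sw}(\Phi(v)),\qquad S=\int_0^1T_\lambda^{-1}d\lambda .\]
Both $T_\lambda$ and $S$ are smooth in $(x,v,t)$. At $t=0$ they equal $e^{-\lambda\ad v}$ and $(e^{\ad v}-1)/\ad v$. For small $c_0$ and $t$ they are close to $1$. So $\Phi$ is a local diffeomorphism on $B_{20}$, and
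\[ \Phi^*Z_a=(\pr\circ S|_V)^{-1}\pr(T_1^{-1}a)=Y_a+O(t).\]
Near $x$ a section $a$ of $\Lg^i$ is $a(y)=\widetilde{\alpha(y)}(y)$, with $\alpha$ smooth and $\Lg_x^i$-valued. Since $\alpha\circ\Phi=a(x)+O(t)$ with all derivatives, the estimate follows.

It remains to prove injectivity. For $w\in V$, the field $\Phi^*Z_w$ differs from the constant field $w$ by a small multiple of $|w|$ in $C^1(B_{20})$. So for distinct $v,v'\in B_4$, the contraction principle gives $w\in V$ with $0<|w|\le9$ such that the time one flow of $\Phi^*Z_w$ takes $v$ to $v'$. If $\Phi(v)=\Phi(v')$, then $Z_w$ has a non-constant orbit $y(\lambda)$ of period $1$. But $Z_w=O(t)$ in $C^1(X)$, so this orbit lies in a coordinate patch. There $\int_0^1\dot y=0$, and
\[ \sup|\dot y|\le\sup|\ddot y|\le Ct\sup|\dot y| ,\]
a contradiction for small $t$.
\end{proof}

\subsection{The operator in a chart}
We identify sections over $\Phi(B_4)$ with $F_x$-valued functions on $B_4$, using parallel transport and the square root of the Jacobian. This identification is unitary. Put
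\[ \DD=(st)^mD,\qquad\|u\|_\DD^2=\|u\|^2+\|\DD u\|^2 .\]

\begin{lemma}\label{local}
\begin{enumerate}
\item If $\psi$ ranges over a bounded subset of $C_c^\infty(B_4)$, then $\|[\DD,\psi]u\|\le\eps\|u\|_\DD$.
\item If $u$ lies in the spectral subspace $|\DD|\le K$, then
\[ \|u\|_{C^{\ell+1}(B_1)}\le C_K\,s^{-\kappa/2}\|u\|.\]
\item If $u$ is $C^\ell$ and supported in $\overline B_1$, then
\[ \|\DD u\|\le C\|u\|_{C^\ell},\qquad\|\DD u-s^mD_0u\|\le\eps\|u\|+Ct\|u\|_{C^\ell}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma \ref{chart}, a product of vector fields of total weight $j$, applied to $\psi$, is $O(t^{-j})$. In type (a), $[D,\psi]$ is a sum of such functions, with $j\ge1$, times fixed operators of order at most $m-j$. Then \eqref{words} with $\tau=st$ gives the bound $Cs\|u\|_\DD$.

In type (b), let $|w|_{\rm h}$ be a homogeneous norm. Then
\[ |\psi(\exp_yw)-\psi(y)|\le C\min(1,|w|_{\rm h}/t).\]
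In a local frame of $\Lg$, the maps $y\mapsto\exp_yw$ are diffeomorphisms close to the identity. They induce uniformly bounded operators on $L^2$. Minkowski's inequality gives
\[ \|[D,\psi]\|\le C+C\int|w|_{\rm h}^{-Q-1/2}\min(1,|w|_{\rm h}/t)\,dw\le Ct^{-1/2}.\]
So $\|[\DD,\psi]\|\le Cs^{1/2}$.

(2) The fields $\Phi^*Z_w$, for $w$ in an orthonormal basis of $V$, form a uniformly smooth frame on $B_4$. A product of $j$ of the $\nabla_{Z_w}$ is a sum of terms $t^iR$, with $i\le rj$ and $R$ in a bounded family of operators of order at most $i$. By \eqref{words}, the ordinary Sobolev norm of $u$ of order $j$ on $B_2$ is at most $C_Ks^{-rj}\|u\|$. Take $j=\ell+n+2$ and use the Sobolev embedding.

(3) By Lemma \ref{chart} and the unitarity of our identification, $t^i\nabla_{\natural a}$ becomes $\hat Y_{a(x)}+O(t)$. In type (a) it follows that the coefficients of $t^mD-D_0$ are $O(t)$.

In type (b), substitute $\delta_tw$ for $w$ in \eqref{typeb}. This gives
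\[ t^{1/2}Du(y)=\int\chi_0(\delta_tw)\,k(y,w)\big(u(\exp_y\delta_tw)-u(y)\big)\,dw+t^{1/2}D'u(y).\]
The last term and the region $|w|>1$ contribute uniformly bounded operators on $L^2$, by Minkowski's inequality. After multiplication by $s^{1/2}$ they give $\eps\|u\|$.

The region $|w|\le1$ contributes only for $y\in\Phi(B_3)$. There we identify $\Lg_y$ with $\Lg_x$, which changes the metric, the measure and $k$ by relative errors $O(t)$. The flow defining $\exp_y\delta_tw$ is, in the chart, that of $Y_w+O(t|w|)$. So the integrand differs from that of $D_0u$ by at most $Ct\,|w|\,|w|_{\rm h}^{-Q-1/2}\|u\|_{C^2}$. This is integrable at $w=0$. The same majorant, without the factor $t$, bounds $D_0u$.
\end{proof}

\section{The index theorem as a duality}\label{duality}

\subsection{The Bott element of the diagonal}
Let $\Theta\in K^0(T^*X\times X)$ be the class supported on the set of points $(x,0,x)$ which is given near that set by
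\[ c(v-i\xi)\;\colon\;\Lambda^+\to\Lambda^-,\qquad y=\Phi(v).\]
The Kasparov product over $C(X)$ with $\alpha\in KK^0(C(X),\CC)$ gives $\Theta\otimes\alpha\in K^0(T^*X)$. The next statement is the duality of \cite{Ka88,CS}. We recall the proof to fix the signs.

\begin{proposition}\label{PD}
$\Op(\Theta\otimes\alpha)=\alpha$.
\end{proposition}
\begin{proof}
Write $\alpha=\Op(\sigma)$. By the families index theorem \cite{AS4}, $\Theta\otimes\alpha$ is the index, along the variables $(y,\eta)$, of the product $\sigma(y,\eta)\cdot c(v-i\xi)$. This class is supported at $y=x$, so we may replace $\sigma(y,\eta)$ by $\sigma(x,\eta)$. Rotating $(\eta,\xi)$ to $(\xi,-\eta)$ turns it into $\sigma(x,\xi)\cdot c(v+i\eta)$. The second factor is the symbol of $(d+v\wedge)+(d+v\wedge)^*$ on $V$. The kernel of this operator is spanned by the Gaussian, so its $O(n)$-equivariant index is $1$. Hence $\Theta\otimes\alpha=\sigma$.
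\end{proof}

\subsection{A family of operators}
For $(x,\xi)\in\Sigma X$ and $y\in X$, put $z=v-i\xi$ if $y=\Phi(v)$ with $v\in B_4$ and $\xi$ is finite. Otherwise put $z=\infty$. Choose smooth non-decreasing functions $\vartheta$ and $\beta$ such that $\vartheta=0$ on $[0,2]$, $\beta(\lambda)=\lambda$ on $[0,\frac32]$, and $\vartheta=\pi/2$, $\beta=2$ on $[3,\infty)$.

Let $\BB^-=\Lambda^-$, and let $\BB^+\subset\Lambda$ be the image of the isometry
\[ \iota\;\colon\;\Lambda^+\to\Lambda,\qquad\iota(e)=\cos\vartheta(|z|)\,e+\sin\vartheta(|z|)\,\frac{c(z)}{|z|}e .\]
Let $b$ be the odd self-adjoint endomorphism of $\BB^+\oplus\BB^-$ with
\[ b\,\iota(e)=20\,\beta(|z|)\,\frac{c(z)}{|z|}e .\]
For $|z|\ge3$ we have $\BB^+=\BB^-$ and $b|_{\BB^+}=40$. So these objects extend smoothly over $\Sigma X\times X$, and $[\BB^+]-[\BB^-]$ is the image of $\Theta$. Note that $|b|=20\beta(|z|)$. For $|z|\le\frac32$ we have $\BB^\pm=\Lambda^\pm$ and $b=20\,c(z)$.

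Let $\Pi$ be the projection of $\Lambda\oplus\Lambda^-$ onto $\BB^+\oplus\BB^-$, and extend $b$ by zero on the complement. As functions of $y$, both $\Pi$ and $b$ are a constant plus an element of a bounded subset of $C_c^\infty(B_4)$. So Lemma \ref{local}(1) applies to them. Define the odd operator
\[ L(x,\xi)=\Pi\DD\Pi+\Gamma_F\,b\qquad\text{on }L^2\big(X,F\otimes(\BB^+\oplus\BB^-)\big),\]
and put $\|u\|_L^2=\|u\|^2+\|Lu\|^2$.

\begin{lemma}\label{family}
For small $s$, $L$ is self-adjoint, and its resolvent is compact and norm continuous on $\Sigma X$. The class $\Ind L\in K^0(\Sigma X)$ is the image of $\Theta\otimes[P]$. Moreover
\begin{equation}\label{square}
\big|\,\|Lu\|^2-\|\DD u\|^2-\|bu\|^2\,\big|\le\eps\|u\|_\DD^2 .
\end{equation}
\end{lemma}
\begin{proof}
The operator $\Pi\DD\Pi+(1-\Pi)\DD(1-\Pi)$ differs from $\DD$ by $(2\Pi-1)[\DD,\Pi]$. This has relative bound $\eps$, and depends continuously on $(x,\xi)$. The Kato--Rellich theorem gives the first assertion.

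The difference also has order $m-1$. By \eqref{resolvent}, the bounded transforms of the two operators differ by a continuous family of compact operators. The term $\Gamma_Fb$ is bounded and does not affect the index. So $\Ind L$ is the product of $[\BB^+]-[\BB^-]$ with $[P]$.

For $u=\Pi u$ we have $\|\Pi\DD u-\DD u\|\le\eps\|u\|_\DD$. Since $\DD$ anticommutes with $\Gamma_F$, the cross term in $\|Lu\|^2$ is $\ang{\Gamma_F[b,\DD]u,u}$. This is at most $\eps\|u\|_\DD^2$ in absolute value, which proves \eqref{square}.
\end{proof}

By \eqref{square}, the norms $\|\cdot\|_L$ and $\|\cdot\|_\DD$ are uniformly equivalent, and
\begin{equation}\label{blower}
\|bu\|\le\|Lu\|+\eps\|u\| .
\end{equation}
In particular $L^2\ge2$ for $|\xi|\ge1$.

\section{Computation of the $K$-cycle}\label{computing}

\subsection{Finite sections}
Call a Hermitian form on a graded Hilbert space \emph{$\Gamma$-definite} if it is uniformly positive on the even part and uniformly negative on the odd part. Such forms are invertible, and they form a convex set containing $\Gamma$. For an odd self-adjoint operator $L$, let $q_L$ be the form on $\Dom L$ given by the right side of \eqref{A}, with $L$ in place of $L_0$.

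\begin{lemma}\label{sections}
Let $L$ be a family of odd self-adjoint operators over a compact space $S$, with compact, norm continuous resolvent. Let $W$ be a graded vector bundle of finite rank on $S$, with a Hermitian form $q$. Let $S_0\subseteq S$ be closed. Assume that, off the interior of $S_0$, we have $L^2\ge2$ and $q$ is $\Gamma$-definite. Assume that, over $S_0$, $W$ is a graded subbundle of $\Dom L$ and
\begin{enumerate}
\item every $w\in\Dom L^2$ is within $\frac18\|(1+L^2)w\|$ of $W$ in the norm $\|\cdot\|_L$;
\item $|q(u)-q_L(u)|\le\frac14\|u\|_L^2$ for $u\in W$.
\end{enumerate}
Then $q$ is non-degenerate, and $\Ind L=[\Neg q]-[W^-]$ in $K^0(S)$, where $\Neg q$ is the negative eigenbundle.
\end{lemma}
\begin{proof}
We work in the Hilbert space $\Dom L$ with the norm $\|\cdot\|_L$. Since $(L-\Gamma)^2=1+L^2$, the form $q_L$ is represented by
\[ U=\frac{2L+\Gamma(L^2-1)}{1+L^2}=\Gamma+2(L-\Gamma)^{-1}.\]
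This is a self-adjoint unitary, and $U-\Gamma$ is compact. The projection $\frac12(1-U)$ is the graph projection of $-L$ restricted to the even part. So
\[ \Ind L=[\tfrac12(1-U)]-[\tfrac12(1-\Gamma)].\]
Where $L^2\ge2$, the operator $U$ is $\Gamma$-definite. Straight line homotopies to $\Gamma$ show that both sides of the asserted equality come from $K^0(S_0,\partial S_0)$. We compare them there.

Let $e$ be the orthogonal projection onto $W$. It commutes with $\Gamma$. If $w=(L-\Gamma)^{-1}u$, then $\|(1+L^2)w\|=\|u\|_L$. So (1) gives $\|(1-e)(U-\Gamma)\|\le\frac14$. Hence
\[ \|U-eUe-(1-e)\Gamma\|=\|(U-\Gamma)-e(U-\Gamma)e\|\le\tfrac12 .\]
Let $U'$ be the operator which represents $q$ on $W$ and equals $\Gamma$ on $W^\perp$. By (2), $\|U-U'\|\le\frac34$. So the segment from $U$ to $U'$ consists of invertible operators, equal to $\Gamma$ modulo compacts. Over $\partial S_0$ they are $\Gamma$-definite. Thus $q$ is non-degenerate, and $U$ and $U'$ define the same relative class. The class of $U'$ is $[\Neg q]-[W^-]$.
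\end{proof}

\subsection{Approximating the low spectrum}
If $|\xi|\le1$ and $|v|\le1$, then $|z|<\frac32$. So over $\{|\xi|\le1\}$ the chart $\Phi$ identifies $W$ with a graded subbundle of $\Dom L$.

\begin{lemma}\label{approx}
For small $s$ and $|\xi|\le1$, condition (1) of Lemma \ref{sections} holds.
\end{lemma}
\begin{proof}
Let $\|(1+L^2)w\|\le1$. Then $\|w\|_L^2+\|Lw\|_L^2\le1$. Fix $\chi,\chi'\in C_c^\infty(B_1)$ with values in $[0,1]$, such that $\chi=1$ on $B_{1/2}$ and $\chi'=1$ on the support of $\chi$.

{\vskip 6pt\noindent\bf Localizing in space.}
On the support of $1-\chi$ we have $|b|\ge10$. By \eqref{blower} and Lemma \ref{local}(1),
\[ 10\,\|(1-\chi)u\|\le\|Lu\|+\eps\|u\|_L\qquad(u\in\Dom L).\]
Apply this to $u=w$ and $u=Lw$. We get
\[ \|(1-\chi)w\|_L^2\le\|(1-\chi)w\|^2+\|(1-\chi)Lw\|^2+\eps\le\tfrac1{100}+\eps .\]

{\vskip 6pt\noindent\bf Localizing in frequency.}
Put $g=\chi(Lw-\Gamma_Fbw)$. By Lemma \ref{local}(1), $\|g\|_\DD\le C$ and $\|\DD\chi w-g\|\le\eps$. Let $e_K$ be the spectral projection of $\DD$ for $[-K,K]$. Then
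\[ \|(1-e_K)\chi w\|\le C/K,\qquad\|\DD(1-e_K)\chi w\|\le\|(1-e_K)g\|+\eps\le C/K+\eps .\]
Put $w_1=\chi'e_K\chi w$. It is supported in $B_1$ and takes values in $F_x\otimes(\Lambda^+\oplus\Lambda^-)$, because $e_K$ does not act on the second factor. Since $\chi w-w_1=\chi'(1-e_K)\chi w$, we have
\[ \|\chi w-w_1\|_L\le C/K+\eps .\]
Fix $K$ so that $C/K\le1/100$.

{\vskip 6pt\noindent\bf Polynomial approximation.}
By Lemma \ref{local}(2), the function $w_1/(1-|v|^2)^{\ell+1}$ has $C^{\ell+1}$ norm at most $Cs^{-\kappa/2}$. Jackson's theorem \cite{BBL} approximates a compactly supported $C^{\ell+1}$ function $f$, in $C^\ell(B_1)$, by a polynomial of degree at most $N$, with error at most $CN^{-1}\|f\|_{C^{\ell+1}}$. By Lemma \ref{local}(3), $w_1$ is therefore within $Cs^{-\kappa/2}/N=\eps$ of $W$ in $\|\cdot\|_L$.

Altogether $w$ is within $\frac1{10}+\frac1{100}+\eps<\frac18$ of $W$.
\end{proof}

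\subsection{The general formula}

\begin{proof}[Proof of Theorem \ref{genthm}]
Apply Lemma \ref{sections} with $S=\Sigma X$ and $S_0=\{|\xi|\le1\}$. Take for $q$ the form \eqref{A}, rescaled outside $S_0$ so that it extends to infinity. For $|\xi|\ge1$ we have $L^2\ge2$, and $q$ is $\Gamma$-definite by \eqref{Axi}. Condition (1) is Lemma \ref{approx}.

We check (2). An element $u\in W$ is, on $B_1$, a polynomial of degree at most $N+2\ell+2$. The inequalities of Markov and Nikolskii give
\[ \|u\|_{C^\ell}\le CN^{2\ell+n+1}\|u\| .\]
Since $t\le N^{-\kappa}$, Lemma \ref{local}(3) gives $\|\DD u-s^mD_0u\|\le\eps\|u\|$. Also $bu=20\,c(v-i\xi)u$ and $\|\Pi\DD u-\DD u\|\le\eps\|u\|_L$. Hence
\[ \|Lu-L_0u\|\le\eps\|u\|_L .\]
Applied to $u^+$ and $u^-$, this gives $|q(u)-q_L(u)|\le\eps\|u\|_L^2$.

So for small $s$ the matrix $A$ is invertible, and $\Ind L=[E]-[\pi^*W^-]$. By Lemma \ref{family} this is the image of $\Theta\otimes[P]$. Proposition \ref{PD} and \eqref{clutch} give
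\[ [P]=\Op(\Theta\otimes[P])=\mu(\Sigma X,E,\pi).\qedhere\]
\end{proof}

\subsection{Second order operators in higher step}\label{final}

We prove Theorem \ref{sublap}. We first build a symbol of index $\pm2$ from the operators $\Delta^{-1/2}T_j\Delta^{-1/2}$, and then make it linear in them.

{\vskip 6pt\noindent\bf The group.}
Let $(r_1,\dots,r_d)$ be $(3)$ if $r=3$, $(3,4)$ if $r=4$, and $(3,r,r)$ if $r\ge5$. Put $r_0=2$. The Lie algebra $\Lg$ has a basis consisting of $Z$, of weight $1$, and $A_{j,k}$, of weight $k$, for $0\le j\le d$ and $1\le k\le r_j$. The only non-zero brackets are $[Z,A_{j,k}]=A_{j,k+1}$. This algebra is stratified of step $r$. It is rational, so $G$ has a compact quotient $X$. We have
\[ \Delta=-Z^2-\sum_jA_{j,1}^2,\qquad T_j=A_{j,2},\]
and $T_0$ is central.

Let $\PP$ be the vector space of tuples $p=(p_1,\dots,p_d)$ of real polynomials with $\deg p_j<r_j$. Put $p_0(y)=y$. Up to dilation, the irreducible representations in which $-iT_0>0$ are parametrized by $\PP$. They act on $L^2(\RR)$ by $Z\mapsto\partial_y$ and $A_{j,k}\mapsto ip_j^{(k-1)}$. Thus
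\[ \Delta\mapsto H_p=-\partial_y^2+y^2+|p(y)|^2,\qquad-iT_j\mapsto p_j' .\]
These representations define an ideal $I\cong C_0((0,\infty)\times\PP,\mathcal K)$ of $C^*(G)$.

The involution $(\sigma p)(y)=-p(-y)$ preserves the orientation of $\PP$, because $\sum_{j\ge1}\lceil r_j/2\rceil$ is even. Call $p$ \emph{generic} if $\deg p_1=2$ and $1,y,p_1,\dots,p_d$ are linearly independent. The generic $p$ form a dense open set, on which $\sigma$ acts freely.

Let $\lambda(p)$ be the lowest eigenvalue of $H_p$. It is simple, with positive normalized eigenfunction $\phi_p$ and eigenprojection $e_p$. All other eigenvalues are at least $3$, by comparison with the harmonic oscillator. Also $\lambda(0)=1$, and $\lambda(p)\to\infty$ as $p\to\infty$. Put $\Omega=\{\lambda<3\}$.

Let $B$ be the $C^*$-algebra, without a unit adjoined, generated by the order zero symbols
\[ R_j=\Delta^{-1/2}(-iT_j)\Delta^{-1/2},\qquad0\le j\le d .\]
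An element of $B$ is determined by its images in the non-trivial irreducible representations.

\begin{lemma}\label{corner}
Let $h$ be a $\sigma$-invariant continuous function with compact support in the generic part of $\Omega$. Then $B$ contains an element which equals $h(p)e_p$ at each $p\in\PP$, and vanishes in all representations with $-iT_0\le0$.
\end{lemma}
\begin{proof}
All fields below are understood to vanish where $-iT_0\le0$. The symbol $R_0$ equals $H_p^{-1}$ at $p$, and is non-positive in those other representations. So $f(H)\in B$ for $f\in C_c(\RR)$, and then $f(H)p_j'f(H)\in B$.

It follows that $f(H)\,w\,f(H)\in B$ for every word $w$ in $H$ and the $p_j'$. To see this, insert spectral cutoffs of $H$ between the letters. The result converges in norm as the cutoffs tend to $1$, because the symbols $\Delta^kT_j\Delta^{-k-1}$ have order zero and are bounded.

Take $f$ supported in $(-\infty,3)$. We find that $B$ contains
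\[ f(\lambda(p))^2\,\omega_p(w)\,e_p,\qquad\omega_p(w)=\ang{w\phi_p,\phi_p}.\]
By the Stone--Weierstrass theorem on $\Omega$, it remains to show that if $p$ is generic and $\omega_{\tilde p}=\omega_p$, then $\tilde p\in\{p,\sigma p\}$. Note that $\omega_{\sigma p}=\omega_p$, by reflection in $y$.

Suppose that a polynomial $w$ in the letters vanishes at $p$, and is a multiplication operator at $\tilde p$. Then it vanishes at $\tilde p$, because $\omega_{\tilde p}(w^*w)=0$ and $\phi_{\tilde p}>0$. Let $\eta$ be the affine function of the letter $-iT_1$ which equals $y$ at $p$. At $\tilde p$ it equals $\alpha y+y_0$ for some constants $\alpha,y_0$. We transfer the relations
\[ [[H,\eta],\eta]=-2,\qquad-iT_j=p_j'(\eta),\qquad H+\tfrac14[H,\eta]^2=\eta^2+|p(\eta)|^2\]
from $p$ to $\tilde p$, in this order. The first gives $\alpha=\pm1$. Replacing $\tilde p$ by $\sigma\tilde p$ if necessary, we have $\alpha=1$. The second gives $\tilde p(y)=p(y+y_0)+c$ with $c\in\RR^d$. The third then gives
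\[ -2y_0y+2c\cdot p(y)+y_0^2+|c|^2=0 .\]
Since $p$ is generic, $y_0=0$ and $c=0$.
\end{proof}

{\vskip 6pt\noindent\bf A symbol of index $\pm2$.}
The dimension of $X\times\PP$ is $3+2\dim\PP$, which is odd. Choose a small ball in $X\times\Omega$, over the generic set and disjoint from its image under $\sigma$. Let $u_0\colon X\times\PP\to U(k)$ be a Bott generator supported in this ball, and put $u=u_0\cdot\sigma^*u_0$. Since $\sigma$ preserves orientation,
\[ \int_{X\times\PP}\ch(u)=\pm2 .\]
By Lemma \ref{corner}, $a=1+(u-1)e_p$ is a unitary in $1+M_k(C(X)\otimes B)$.

The class of $a$ in $K_0(C(X)\otimes C^*(G))$ is that of the full symbol $1+f(\Delta)(a-1)$, where $f=0$ near $0$ and $f=1$ near $\infty$. Along each dilation orbit in $(0,\infty)\times\PP$, this is the linear path from $1$ to $a$. By the suspension lemma of \cite[section 6.2]{BvE}, and since $e_p$ has rank one, the class is the image of
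\[ [u]\in K^1(X\times\PP)\cong K_0(C(X)\otimes I).\]

We now use two results of Mohsen \cite{Mo22}. First, the Connes--Thom map is an isomorphism between the $K$-theory of an invariant open cone in $\Lg^*$ and that of the corresponding ideal of $C^*(G)$, compatibly with inclusions. The cone of $I$ is a half-space. So $K_*(I)\to K_*(C^*(G))$ is an isomorphism of infinite cyclic groups. Second, the index of a Heisenberg-elliptic differential operator is the Atiyah--Singer index of the Connes--Thom preimage of its symbol class. As $X$ is parallelizable, any such operator with the symbol class of $a$ has index $\pm\int\ch(u)=\pm2$.

{\vskip 6pt\noindent\bf Linearization.}
Approximate $a$ by $1+a'$, where $a'$ is a non-commutative polynomial in the $R_j$, with smooth matrix coefficients on $X$ and no constant term. For a close approximation, $1+a'$ is invertible and homotopic to $a$.

We now apply Higman's linearization trick. If a monomial of degree at least two in $a'$ is written as $a_1a_2$, with both factors of positive degree, then
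\[ \begin{pmatrix}1&a_1\\0&1\end{pmatrix}\begin{pmatrix}1+a'&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-a_2&1\end{pmatrix}=\begin{pmatrix}1+a'-a_1a_2&a_1\\-a_2&1\end{pmatrix}.\]
This replaces the monomial by monomials of lower positive degree. It preserves invertibility and the class in $K_1$. After finitely many steps we reach an invertible symbol $1+\sum_j\gamma_jR_j$ with the class of $a$.

The principal symbol of $P_\gamma$ is $\Delta^{1/2}(1+\sum_j\gamma_jR_j)\Delta^{1/2}$. So $P_\gamma$ is Heisenberg-elliptic. The positive factors do not change the symbol class, and therefore $\Ind P_\gamma=\pm2$. This proves Theorem \ref{sublap}.\qed

\end{document}
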